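\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\title{Hamiltonicity of regular graphs with a constant additive spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for an absolute constant $C$, every large $(n,d,\lambda)$-graph with $\lambda\le d-C$ and $d\ge(\log n)^{500}$ is Hamiltonian. The condition on $\lambda$ is optimal up to the value of $C$. In this range of degrees, and up to that value, this answers a question of M\"uyesser. The result follows from a criterion in terms of effective resistances that requires no global expansion.

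We split the graph into expanders and use Hamilton routers to merge cycles inside each of them. The paths joining the expanders are selected with a higher-rank form of the Kadison--Singer theorem, which avoids the logarithmic loss of random sampling.
\end{abstract}

\section{Introduction}

A $d$-regular graph on $n$ vertices is an $(n,d,\lambda)$-graph if all its adjacency eigenvalues, apart from one copy of $d$, lie in $[-\lambda,\lambda]$. Krivelevich and Sudakov \cite{KS03} conjectured that such a graph is Hamiltonian once $\lambda/d$ is below a small absolute constant. This was proved by Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS}.

How close to $d$ can $\lambda$ be taken? For a perfect matching, $\lambda\le d-2$ suffices when $n$ is even \cite[Theorem~4.3]{KS06}. M\"uyesser \cite{M} asked whether the same condition forces a Hamilton cycle. Brada\v c and Janzer \cite{BJ} showed that $\lambda/d$ may tend to $1$ when the degree is polylogarithmic, and their bound was improved as follows.

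\begin{theorem}[M\"uyesser \cite{M}]
For some absolute constant $C$, an $(n,d,\lambda)$-graph is Hamiltonian whenever $\lambda\le(1-\delta)d$ and $d\ge C\delta^{-6}(\log n)^3$, where $0<\delta<1$.
\end{theorem}

This asks for a gap $d-\lambda$ of order at least $d^{5/6}(\log n)^{1/2}$. We show that a constant gap is enough.

\begin{theorem}\label{thm:gap}
There is an absolute constant $C$ such that the following holds for all large $n$ and all $d\ge(\log n)^{500}$. Every $(n,d,\lambda)$-graph with $\lambda\le d-C$ is Hamiltonian. So is every $d$-regular bipartite graph on $n$ vertices whose second largest eigenvalue is at most $d-C$.
\end{theorem}

One cannot take $C<1/2$. For $4\mid d$, delete a matching of $d/4$ edges from each of two copies of $K_{d+1}$, and join a new vertex to the $d$ vertices that lost an edge. This graph has a cut vertex, and interlacing gives $\lambda\le d-1/2+o(1)$.

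We deduce Theorem~\ref{thm:gap} from a more general statement. The \emph{double cover} of a graph $G$ on $V$ is the bipartite graph on two copies $V^+,V^-$ of $V$ in which $u^+v^-$ is an edge whenever $uv\in E(G)$. In a $d$-regular graph, the average effective resistance of an edge is about $2/d$. We only ask that no edge of the double cover be much worse than this.

\begin{theorem}\label{thm:main}
There is an absolute constant $\eps>0$ such that the following holds for all large $n$. Let $G$ be a connected $d$-regular graph on $n$ vertices with $d\ge(\log n)^{500}$. If every edge of the double cover of $G$ has effective resistance at most $(2+\eps)/d$, then $G$ is Hamiltonian.
\end{theorem}

\begin{corollary}\label{cor:drg}
For large $n$, every connected distance-regular graph with $n$ vertices and degree at least $(\log n)^{500}$ is Hamiltonian.
\end{corollary}

We have not optimised the exponent $500$. Our argument does not reach the constant $2$ in M\"uyesser's question, and it does not cover graphs of bounded degree.

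\medskip
\noindent\textbf{Remarks on the proof and on earlier work.}
A graph with a constant gap may consist of clusters of about $d$ vertices, each attached to the rest through boundedly many vertices. A random vertex sample then damages a positive proportion of the clusters, and deleting a few badly placed vertices can destroy Hall's condition. We therefore require every structure that we set aside to be \emph{thin}, meaning that it takes only a small part of each cut.

We first split almost all edges into expanders, called cores. In each core we reserve a gadget that can merge all cycles passing through a sparse set of its edges (Sections~\ref{sec:router} and~\ref{sec:res}). We then join the cores by a thin family of short paths (Section~\ref{sec:con}). Finally we cover the remaining vertices so that every cycle can be handed to some gadget (Section~\ref{sec:long}).

Section~\ref{sec:router} is a directed, weighted version of the argument in \cite{M}. It uses the Hamilton routers of \cite{BMMP}, comparators built from cycles as in \cite{HMMP,M}, matrix subsampling as in \cite{FHMV,M}, and random walks with prescribed ends as in \cite{BJ}. Lemma~\ref{lem:iso} is in the spirit of estimates for random submatrices \cite{BT}. The use of thin trees in building tours comes from \cite{AGMOS}. The idea of obtaining them from the Kadison--Singer theorem \cite{MSS} comes from \cite{HO,AOG}.

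\section{Spectral tools, cores and thin sets}\label{sec:tools}

From now on $G$ is as in Theorem~\ref{thm:main}, and $B$ is its double cover. Put $L=\log n$ and
\[
\gamma=L^{-3},\qquad \rho=L^{-20},\qquad \rho_0=L^{-30},\qquad \eta=L^{-31},\qquad T=\lceil L^{60}\rceil .
\]
Implied constants are absolute, and $n$ is large in terms of $\eps$. An event holds \emph{whp} if it fails with probability $n^{-\omega(1)}$. We take union bounds over $n^{O(1)}$ such events without comment.

For edge weights $w$, write $\cE_w(f)=\sum_{ab}w_{ab}(f(a)-f(b))^2$ and $w(\partial U)=\cE_w(\one_U)$. The resistance of an edge $ab$ is the maximum of $(f(a)-f(b))^2/\cE_w(f)$. We give all edges of $G$ and $B$ weight $1/d$, and write $\cE$ for the resulting form on $B$. With these weights, every edge of $B$ has resistance at most $2+\eps$.

\subsection{Sampling and rebalancing}

We use the matrix Bernstein inequality \cite{Tropp} in the following form. In dimension one it is Chernoff's bound.

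\begin{lemma}\label{lem:conc}
Let $Z_i$ be independent random positive semidefinite matrices of dimension $n^{O(1)}$, with $\|Z_i\|\le c$ and $\|\sum\E Z_i\|\le\mu$. Then whp $\|\sum(Z_i-\E Z_i)\|=O(L\sqrt{c\mu}+cL^2)$. In particular, whp $\|\sum Z_i\|^{1/2}\le\sqrt\mu+O(L\sqrt c)$.
\end{lemma}

Suppose that the columns of a matrix $M$ have squared norm at most $c$, and form $M'$ by keeping each column independently with probability $q$. Applying the lemma to the outer products of the kept columns gives, whp,
\begin{equation}\label{eq:sample}
\|M'\|\le\sqrt q\,\|M\|+O(L\sqrt c).
\end{equation}
By conditioning on the number of kept columns, as in \cite{M}, this also holds for a uniformly random set of columns of density $q$. The same applies to rows.

For a weighted bipartite graph with sides $V_1,V_2$ and degrees $w(a)$, put
\[
D_w(U)=\sum_{a\in U\cap V_1}(1-w(a))-\sum_{b\in U\cap V_2}(1-w(b)).
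\]
An $m\times m$ nonnegative matrix $W$ is a \emph{$(\theta,g)$-mixer} if its row and column sums are $1\pm\theta$ and $\|W-J/m\|\le1-g$, where $J$ is the all-ones matrix.

\begin{lemma}\label{lem:flow}
If $\beta<1$ and $|D_w(U)|\le\beta\,w(\partial U)$ for all $U$, then there is a doubly stochastic weighting $w'$ with $w'_e=(1\pm\beta)w_e$ for every edge $e$. In particular, the graph has a perfect matching. The hypothesis holds with $\beta=3\theta/g$ for any $(\theta,g)$-mixer with $\theta\le g/10$.
\end{lemma}

\begin{proof}
The required change of weights is a flow with capacities $\beta w_e$, and the hypothesis is the cut condition for its existence. For a mixer, we may assume that $|U|\le m$, by taking complements. Let $f=\one_U-|U|/2m$. The sums of $f$ over the two sides are opposite, so $w(\partial U)=\cE_w(f)\ge(g-\theta)\|f\|^2\ge(g-\theta)|U|/2$. On the other hand, $|D_w(U)|\le\theta|U|$.
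\end{proof}

\subsection{Cores}

A \emph{core} is a connected weighted bipartite graph $X$ whose degrees $\delta_a=\delta_a^X$ are at least $\eta/8$, and for which the biadjacency matrix $(w_{ab}/\sqrt{\delta_a\delta_b})$ has second singular value at most $1-\gamma$. If $\bar f$ is the degree-weighted mean of $f$ on $X$, then
\begin{equation}\label{eq:poinc}
\sum_a\delta_a(f(a)-\bar f)^2\le\cE_X(f)/\gamma .
\end{equation}

\begin{lemma}\label{lem:cores}
The edges of a weighted graph with at most $2n$ vertices and degrees at most $1$ can be partitioned into cores and a remainder in which every vertex set $S$ spans weight at most $\eta|S|$.
\end{lemma}

\begin{proof}
It suffices to find a core whenever some $S$ spans weight more than $\eta|S|$. Pass to a bipartite subgraph on $S$ of weight $w\ge\eta|S|/2$. Repeatedly delete a vertex of degree below $\eta/8$. When there is no such vertex, delete the edges of a cut of conductance below $\phi=1/(16L)$ in some component.

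The vertex deletions cost at most $w/4$. Charge each cut to its side of smaller volume, at rate $\phi$ per unit of degree. A vertex is charged at most $\log_2(16n/\eta)\le2L$ times, so the cuts cost at most $4\phi Lw=w/4$. Thus some component survives. By Cheeger's inequality its spectral gap is at least $\phi^2/2\ge\gamma$.
\end{proof}

Fix such a partition of $G$. Order $V$ so that each vertex sends remainder weight at most $2\eta$ to later vertices, and call a remainder edge \emph{light at} its earlier end.

\subsection{Thin sets}

Let $P$ be the weighted adjacency operator of $B$, so that $\cE(f)=\langle f,(I-P)f\rangle$. For an edge $ab$ of $B$, let $\chi=\one_a-\one_b$. The identity $\frac1{1-x}=1+x+\frac{x^2}{1-x}$ shows that the resistance of $ab$ equals
\begin{equation}\label{eq:res}
2-2/d+\langle P\chi,(I-P)^+P\chi\rangle ,
\end{equation}
where $(I-P)^+$ is the pseudoinverse. This gives the first of the following inequalities. The other two hold because $\|P\|\le1$.
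\begin{equation}\label{eq:smooth}
(Pf(a)-Pf(b))^2\le2\eps\,\cE(f)\quad(ab\in E(B)),\qquad \|f-Pf\|^2\le2\cE(f),\qquad \cE(Pf)\le\cE(f).
\end{equation}

For $a\in V^+$ and $b\in V^-$ in the same component of $B$, define
\[
\Gamma_{ab}(f)=\E\,(f(a')-f(b'))^2,
\]
where $a'$ and $b'$ are independent uniform neighbours of $a$ and $b$. A set $H$ of disjoint such pairs is \emph{thin} if $\sum_{ab\in H}\Gamma_{ab}(f)\le\cE(f)/100$ for all $f$.

\begin{lemma}\label{lem:remove}
Let $H$ be thin, and let $R$ be the set of vertices it covers. Then $B-R$ has a doubly stochastic weighting $y$ with $y_e=(1\pm0.1)/d$, in which every edge has resistance at most $3$.
\end{lemma}

\begin{proof}
Let $f$ be a function on $B-R$. Extend it to $B$, using only values that it already takes, so that $f(a)=f(b)$ for all $ab\in H$ and $\cE(f)$ is as small as possible. Reset the common value at $a$ and $b$ to the value at a random neighbour of $b$. The expected energy of the edges at $a$ and $b$ is then at most $3\Gamma_{ab}(f)$, so by minimality it was at most this before. Hence the edges meeting $R$ carry energy at most $0.03\,\cE(f)$.

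Apply this to $f=\one_U$, and let $w$ be the weighting of $B-R$ by $1/d$. The extension adds equally many vertices to both sides of $U$. So $D_w(U)$ is the sum of $(f(a)-f(b))/d$ over the edges $ab$ meeting $R$, written with $a\in V^+$. Thus $|D_w(U)|\le0.1\,w(\partial U)$, and Lemma~\ref{lem:flow} gives $y$. Finally, for any $f$ and any edge $ab$ of $B-R$, we have $(f(a)-f(b))^2\le(2+\eps)\cE(f)\le3\cE_y(f)$.
\end{proof}

To check thinness, regard the functions on $B$, modulo those constant on components, as a Euclidean space with squared norm $\cE$. For a pair $e=uv$ of vertices of $G$ with $u^+,v^-$ in one component of $B$, let $A_e$ be the positive semidefinite operator on this space with quadratic form
\[
f\mapsto\Gamma_{u^+v^-}(Pf)+\Gamma_{v^+u^-}(Pf).
\]
For a set $F$ of pairs, put $A_F=\sum_{e\in F}A_e$. When $e$ is an edge, each term of $\Gamma$ compares the ends of a walk of length three. So \eqref{eq:smooth} gives
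\begin{equation}\label{eq:A}
\tr A_e=O(\eps)\quad(e\in E(G)),\qquad\qquad \frac1d\sum_{e\in E(G)}A_e\preceq9I .
\end{equation}

\begin{lemma}\label{lem:thin}
Let $F$ be a set of pairs forming a linear forest on $V$. Suppose that $\|A_F\|\le10^{-3}$, and that every vertex of $G$ has at most $10^{-3}d$ neighbours in $V(F)$. Direct each path of $F$. Then the pairs $u^+v^-$, taken over all arcs $u\to v$, form a thin set.
\end{lemma}

\begin{proof}
Write $f=Pf+h$. Then $\Gamma_{ab}(f)\le3\Gamma_{ab}(Pf)+3\E h(a')^2+3\E h(b')^2$. The sum over all pairs is at most $3\cdot10^{-3}(\cE(f)+\|h\|^2)\le\cE(f)/100$.
\end{proof}

\section{Hamilton routers in mixers}\label{sec:router}

The next lemma is our tool for merging cycles. Its hypothesis is unchanged by permuting the columns of $W$, which will let us apply it however the rest of the graph is covered.

\begin{lemma}\label{lem:mixer}
Let $m\le n$, and let $W$ be an $m\times m$ $(L^{-7},\gamma/2)$-mixer with entries at most $L^{-40}$. Then the digraph formed by the positive entries of $W$ has a Hamilton cycle.
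\end{lemma}

\begin{proof}
By Lemma~\ref{lem:flow}, we may assume instead that $W$ is doubly stochastic, has entries at most $2L^{-40}$, and satisfies $\|W-J/m\|\le1-\gamma/3$. In particular, $m\ge L^{40}/2$. Put $\tau=\lceil L^5\rceil$, so that all entries of $W^s$ are $(1\pm\frac12)/m$ when $s\ge\tau/3$. Call a set $Z$ \emph{$\sigma$-sparse} if every vertex sends weight at most $\sigma$ to $Z$ and receives at most $\sigma$ from it. The same bounds then hold for every positive power of $W$.

Choose disjoint uniformly random sets $U,U'$ of size $t=\lfloor mL^{-14}\rfloor$ and $Q,Q'$ of size $\lfloor mL^{-12}\rfloor$. Whp, the weight that any vertex sends to or receives from any of these sets is its density times $1\pm L^{-11}$. Also whp, \eqref{eq:sample} holds for the rows $U'$ and for the columns $U$ of $W-J/m$. Fix such sets. Their union $Z_0$ is $3L^{-12}$-sparse.

\step{Comparators.}
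Let $\ell\in[L,L+2]$ be even. After deleting any $2t\ell$ vertices, the arcs from $Q$ to $Q'$ still form a bipartite graph of average degree at least $L^{20}$. A graph with $N$ vertices and more than $100\ell N^{1+1/\ell}$ edges contains a $2\ell$-cycle \cite{BS}. So this bipartite graph has $t-1$ disjoint $2\ell$-cycles.

Consider one of them, $a_1b_1\cdots a_\ell b_\ell$, with $a_i\in Q$. Suppose that we add a directed path, called a \emph{wire}, from $b_i$ to $a_{i+2}$ for each $i\le\ell-2$. Together with the wires, the arcs $a_ib_i$ form two paths, from $a_1$ to $b_{\ell-1}$ and from $a_2$ to $b_\ell$. The arcs $a_ib_{i-1}$, with $b_0=b_\ell$, instead give two paths from $a_1$ to $b_\ell$ and from $a_2$ to $b_{\ell-1}$, covering the same vertices. We call this a \emph{comparator}, with inputs $a_1,a_2$, outputs $b_{\ell-1},b_\ell$, and two states.

We also ask for a wire from one output of each comparator, except the last, to one input of the next. We ask for wires from $U$ to the $t$ remaining inputs, and from the $t$ remaining outputs to $U'$, one for each vertex of $U\cup U'$. The starts of all wires are distinct vertices of $Z_0$, and so are their ends. There are at least $t$ wires. Give each a length $\tau$ or $\tau+1$, so that the number of vertices not used by the construction will be divisible by $t$.

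\step{Wires.}
For a wire from $u$ to $u'$, consider the random walk with kernel $W$ and the prescribed length, started at $u$ and conditioned to end at $u'$. In the first half of the walk, the $j$th vertex is $v$ with probability at most $3W^j(u,v)$. The symmetric bound holds in the second half. So the interior meets a given $L^{-6}$-sparse set with probability $O(1/L)$. Two given times divide the walk into three parts, one of length at least $\tau/3$. It follows that the walk visits the same interior vertex at both times with probability $O(L^{-40})$.

Choose the wires one at a time, conditioning each to be a path whose interior avoids $Z_0$ and the earlier wires. As long as the avoided set is $L^{-6}$-sparse, this at most doubles probabilities. The starts and the ends form $3L^{-12}$-sparse sets. Hence, for any vertex, the conditional expectations of the weight it sends to, or receives from, the successive interiors add up to $O(\tau L^{-12})$. One wire contributes $O(\tau L^{-40})$. By the martingale form of Chernoff's bound, whp the avoided set stays $L^{-6}$-sparse and all wires are found.

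\step{Layers.}
Partition the unused vertices uniformly at random into sets $V_1,\dots,V_s$ of size $t$, and put $V_0=U'$ and $V_{s+1}=U$. The used set is $L^{-6}$-sparse. By Chernoff's bound and two applications of \eqref{eq:sample}, whp each matrix $\frac mtW[V_i,V_{i+1}]$ is an $(O(L^{-6}),\gamma/4)$-mixer. By Lemma~\ref{lem:flow} each has a perfect matching. These matchings cover the unused vertices by disjoint paths from $U'$ to $U$.

Any choice of states now gives a cycle factor in which every cycle passes through a comparator. Choose states minimising the number of cycles. The two paths of each comparator lie on the same cycle, since otherwise changing its state would merge two cycles. Consecutive comparators are joined by a wire, so there is only one cycle.
\end{proof}

\section{A thin reservoir}\label{sec:res}

A sparse random sample need not be thin, but it becomes thin after we discard a small part of it. To make this precise, consider matrices $Z_1,\dots,Z_N$. Each binary digit divides the indices into two classes. Call $j$ \emph{isolated} if, for every digit, $\tr(Z_jS)\le L^{-6}$, where $S$ is the sum of the $Z_i$ in the class not containing $j$.

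\begin{lemma}\label{lem:iso}
Let $\omega_1,\dots,\omega_N$ be independent random objects, where $N\le n^{O(1)}$. Let $Z_j=Z_j(\omega_j)$ be positive semidefinite of dimension $n^{O(1)}$, with $\tr Z_j=O(L)$ and $\|\sum\E Z_j\|=O(L^{-17})$.
\begin{enumerate}[label=(\roman*),nosep]
\item Whp, the sum of the $Z_j$ over isolated $j$ has norm at most $\max_j\|Z_j\|+O(1/L)$.
\item If $c_j=c_j(\omega_j)\in[0,c]$ and $\mu=\sum\E c_j\ge cL^{12}$, then whp the sum of the $c_j$ over non-isolated $j$ is at most $L^{-8}\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a digit, with classes $\mathcal I$ and $\mathcal I'$ in either order, and put $S=\sum_{i\in\mathcal I}Z_i$. Whp $\|S\|=O(L^3)$.

For (i), the norm in question is that of the block matrix $(Z_i^{1/2}Z_j^{1/2})$ indexed by isolated $i,j$. Condition on the objects in $\mathcal I$. For $j\in\mathcal I'$, let $C_j$ be the block column $(Z_i^{1/2}Z_j^{1/2})_{i\in\mathcal I}$ if $\tr(Z_jS)\le L^{-6}$, and zero otherwise. The matrices $C_jC_j^{\mathsf T}$ are independent and have norm at most $L^{-6}$. Their expected sum has norm $O(L^{-17}\|S\|)$. By Lemma~\ref{lem:conc}, whp the matrix with columns $C_j$ has norm $O(L^{-2})$.

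Now keep only those blocks $(i,j)$ for which our digit is the first where $i$ and $j$ differ. The result is a direct sum, over the common earlier digits, of submatrices of the last matrix and their transposes. So it too has norm $O(L^{-2})$. Summing over the $O(L)$ digits proves (i).

For (ii), let $Q=\sum_{j\in\mathcal I'}\E[c_jZ_j]$. Then $\|Q\|=O(cL^{-17})$ and $\tr Q=O(L\mu)$. Thus $\tr(QS)$ is a sum of independent terms of size $O(cL^{-16})$ with total mean $O(L^{-16}\mu)$, and whp it is $O(L^{-16}\mu)$. Condition on $\mathcal I$, and sum $c_j$ over those $j\in\mathcal I'$ with $\tr(Z_jS)>L^{-6}$. This sum has mean at most $L^6\tr(QS)$, and its terms are independent and at most $c$. So whp it is $O(L^{-10}\mu)$. Again sum over the digits.
\end{proof}

An \emph{oriented core} is a core $X$ of $G$ with an ordering $(X^1,X^2)$ of its sides. An \emph{$X$-pair} is an element of $X^1\times X^2$; it need not be an edge. Let $\vol X\ge\eta^2d/64$ be the total weight of $X$, and put
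\[
m_X=\lceil\rho\vol X\rceil,\qquad \rho_X=m_X/\vol X,\qquad \kappa(a,b)=w_{ab}/(\delta_a\delta_b)\le L^{-400},
\]
where $w$ denotes the weights of $X$. The \emph{load} of a set $E$ of $X$-pairs is the largest of the sums
\[
\sum_{(a,b)\in E}\kappa(a',b)/\rho_X\quad(a'\in X^1),\qquad\qquad\sum_{(a,b)\in E}\kappa(a,b')/\rho_X\quad(b'\in X^2).
\]
Since $\sum_{a'}\delta_{a'}\kappa(a',b)=1$, a set of load $\theta$ has at most $\theta m_X$ elements.

\begin{lemma}[Reservoir]\label{lem:res}
There are paths in $G$, called \emph{tails}, and a set $Y_X$ of $X$-pairs for each oriented core $X$, with all tails and pairs vertex-disjoint, such that the following hold. The vertices they use are called \emph{reserved}, and all others are \emph{free}.
\begin{enumerate}[label=\textup{(R\arabic*)},nosep]
\item The first vertex of a tail is called a \emph{port}. The last two edges of the tail lie in one core, which \emph{owns} the tail and its port.
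\item The set $F_0$ of all tail edges and pairs satisfies $\|A_{F_0}\|=O(\eps)$. Every vertex has at most $d/L$ reserved neighbours, and at most a tenth of its neighbours in any core are reserved.
\item Every vertex is adjacent to at least $\rho_0d/3$ ports. Every vertex of a core $X$ is adjacent in $X$ to at least $\rho_0\eta^2d/100$ ports owned by $X$.
\item For each oriented core $X$, the last two edges of the tails it owns, read as $X$-pairs, have total load at most $L^{-8}$.
\item Let $E$ be any set of $X$-pairs outside $Y_X$ with load at most $2L^{-8}$. Then the matrix with entries $\kappa(a,b')/\rho_X$, indexed by $(a,b),(a',b')\in Y_X\cup E$, is an $(L^{-7},\gamma/2)$-mixer.
\end{enumerate}
\end{lemma}

\begin{proof}
We sample two kinds of independent objects.

\step{Pairs.}
For each oriented core $X$, sample $m_X$ pairs $(a,b)$. Here $a\in X^1$ and $b\in X^2$ are independent, with probabilities proportional to their degrees in $X$.

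Put $g=Pf$, and let $\bar g$ be its degree-weighted mean on one of the two copies of $X$ in $B$. At any vertex of this copy, $g$ is within $\sqrt{2\eps\cE(f)}$ of its average over the neighbours in $X$. By Cauchy--Schwarz and \eqref{eq:poinc}, that average is within $\sqrt{L^{-400}\cE(f)/\gamma}$ of $\bar g$. Hence $\tr A_{ab}=O(\eps)$ for every $X$-pair. Moreover,
\[
\Gamma_{ab}(g)\le3\E(g(a')-g(a))^2+3\E(g(b')-g(b))^2+3(g(a)-g(b))^2 .
\]
The cores are edge-disjoint, so by \eqref{eq:poinc} the expected sum of $A_{ab}$ over all sampled pairs has norm $O(\rho/\gamma)=O(L^{-17})$.

\step{Tails.}
For each vertex $z$, with probability $\rho_0$, run a simple random walk from $z$ until it first traverses an edge of some core $X$. Then take one more step, along a uniformly random edge of $X$. Keep the result $F$ if it is a path with at most $L$ edges and $\|A_F\|\le C_1\eps$, where $C_1$ is a large absolute constant. Otherwise the object is empty.

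We claim that a walk is kept with probability at least $1/2$. Within $L$ steps, it leaves a vertex along an edge light at that vertex with probability at most $2\eta L$. The probability that each of its first $j$ steps is light at the vertex entered is at most $n(2\eta)^j$, as the matrix of such steps has column sums at most $2\eta$. Repeated vertices have probability $o(1)$.

To bound the norm, let $e_1,e_2,\dots$ be the first $\lfloor L\rfloor$ edges of the unstopped walk. If $j\ge i+2$, then given $e_i$, the edge $e_j$ takes each value with probability at most $2/d^2$. So \eqref{eq:A} gives $\E\tr(A_{e_i}A_{e_j})=O(1/d)$. Passing to the block matrix as in Lemma~\ref{lem:iso},
\[
\Big\|\sum_{i\text{ odd}}A_{e_i}\Big\|\le\max_i\|A_{e_i}\|+\Big(\sum_{i\ne j\text{ odd}}\tr(A_{e_i}A_{e_j})\Big)^{1/2},
\]
which is $O(\eps)$ with probability $1-o(1)$. The same holds for even $i$, and the claim follows. Also, if the first edge is a core edge, the walk is kept with probability $1-o(1)$.

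The uniform distribution is stationary. So, including the extra step, the expected number of kept walks using a given edge is at most $4\rho_0L/d$.

\step{Discarding.}
For an object $F$ of either kind, put $Z=A_F\oplus\eps\diag(\one_{V(F)})$. Each vertex lies in $O(\rho)$ objects in expectation, so Lemma~\ref{lem:iso} applies. Retain only the isolated objects. They are vertex-disjoint, since two objects sharing a vertex have $\tr(Z_iZ_j)\ge\eps^2$.

Property (R2) follows from Lemma~\ref{lem:iso}(i) and Chernoff's bound. Before discarding, the two counts in (R3) have means at least $\rho_0d/2$ and $(1-o(1))\rho_0\eta^2d/64$. So (R3) follows from Chernoff's bound and Lemma~\ref{lem:iso}(ii). Each sum defining the load in (R4) has mean at most $4\rho_0L/\rho=4L^{-9}$, so (R4) holds whp.

For (R5), write $m=m_X$, and let $(a_i,b_i)_{i\le m}$ be all the sampled $X$-pairs. For every $a\in X^1$, the sum $\sum_j\kappa(a,b_j)/\rho_X$ has mean $1$ and is whp $1\pm L^{-100}$. The same holds with the sides exchanged. By Lemma~\ref{lem:iso}(ii), the discarded pairs have load at most $L^{-8}$. This gives the required row and column sums.

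Let $\pi(a)=\delta_a/\vol X$. The kernel $k(a,b)=\kappa(a,b)\vol X-1$ has norm at most $1-\gamma$ as an operator between the $L^2(\pi)$ spaces of the two sides. Apply Lemma~\ref{lem:conc} to the outer products of the vectors $(k(a_i,b)\sqrt{\pi(b)/m})_b$. Then, conditionally on the $a_i$, apply it to those of the vectors $(k(a_i,b_j)/m)_i$. By the bounds on $\kappa$ and on the sums above, all these vectors have squared norm $O(L^{-380})$. So whp
\[
\big\|\big(\kappa(a_i,b_j)/\rho_X\big)_{i,j}-J/m\big\|\le1-\gamma+L^{-100}.
\]
Discarding pairs passes to a submatrix. The rows added for $E$ have row sums at most $2$ and column sums at most $2L^{-8}$, so they form a matrix of norm $O(L^{-4})$. The same holds for the added columns. Finally, $O(L^{-8}m)$ indices are added or removed, which changes $J/m$ by $O(L^{-4})$ in norm. This proves (R5).
\end{proof}

\section{Connecting the cores}\label{sec:con}

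Fix the reservoir. A \emph{connector} is a path between two ports whose inner vertices are free. We regard it as an edge between the owners of its ends, in a multigraph whose vertices are the cores.

\begin{lemma}[Connecting lemma]\label{lem:con}
If $\eps$ is small enough, there is a family of vertex-disjoint connectors forming a spanning tree on the cores. Their edge set $F_1$ can be chosen so that $\|A_{F_1}\|\le10^{-4}$ and every vertex has at most $10^{-4}d$ neighbours in $V(F_1)$.
\end{lemma}

The main tool is the following case of Bownik's higher-rank Kadison--Singer theorem \cite[Theorem~1.2]{Bow}. It is obtained by taking his random variables to be Bernoulli.

\begin{theorem}[Bownik]\label{thm:bow}
Let $Z_i$ be positive semidefinite matrices with $\tr Z_i\le\tau\le1$, and let $\nu_i\in[0,1]$ satisfy $\sum\nu_iZ_i\preceq I$. Then some set $\mathcal J$ of indices satisfies $\|\sum_{i\in\mathcal J}Z_i-\sum_i\nu_iZ_i\|\le4\sqrt\tau$.
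\end{theorem}

We also use four facts about spanning trees and matroids.
\begin{enumerate}[label=(F\arabic*)]
\item (Tutte, Nash-Williams.) A multigraph has $k$ edge-disjoint spanning trees if every partition of its vertices into $s$ parts is crossed by at least $k(s-1)$ edges. Consequently, a weighting with all cuts at least $2$ dominates a convex combination of spanning trees.
\item \cite{AGMOS} If $z$ is a convex combination of spanning trees, there are positive conductances $c_e$ on its support for which $c_eR_c(e)\le2z_e$ for all $e$. Here $R_c$ denotes effective resistance.
\item \cite{AB} If a matroid has $2\Delta$ disjoint bases, then any graph of maximum degree at most $\Delta$ on its ground set has an independent set that is a base. (This is the Aharoni--Berger theorem on a matroid and a complex, combined with the lower bound $|S|/2\Delta$ for the connectivity of the independence complex on a set $S$; see \cite{Mes}.)
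\item \cite{CVZ} Any convex combination of spanning trees is the mean of a random spanning tree for which all nonnegative linear functions satisfy Chernoff's bounds.
\end{enumerate}

We first solve the fractional problem. Let $K$ be a large absolute constant, and take $\eps$ so small that $\xi:=2000\eps K$ is tiny. We may assume that there are at least two cores.

\begin{lemma}\label{lem:frac}
There is a weighting $\nu$ of the connectors with at most six edges in which every cut of the cores has weight at least $K/2$, and the connectors through any given edge of $G$ have total weight $O(\xi/d)$.
\end{lemma}

\begin{proof}
A \emph{stub} at $v$ is a uniformly random edge from $v$ to a port. For a core $X\ni v$, an \emph{$X$-stub} at $v$ is a uniformly random edge of $X$ from $v$ to a port owned by $X$. At each free vertex $h$ we define weighted \emph{arms}, each labelled by a core.
\begin{itemize}[nosep]
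\item For each core $X\ni h$ there is an \emph{open} arm $(h,X)$, with label $X$. Its weight is that of the edges of $X$ from $h$ to free vertices, which is at least $\eta/10$.
\item For each remainder edge $hv$ that is light at a free vertex $v$, take $hv$ followed by a stub at $v$, with total weight $1/d$.
\item Take a stub at $h$, with total weight $2\eta$.
\end{itemize}
Arms of the last two kinds are \emph{closed}, and are labelled by the owner of the port they reach. The arms at $h$ have total weight $1\pm0.1$. Give each ordered pair of arms at a common vertex the product of their weights, and regard it as an edge between their labels. Call this weighting $\nu_0$.

\step{Step 1: every cut has $\nu_0$-weight at least $1/(1000\eps)$.}
Let $S$ be a nonempty proper set of cores. Let $s_h$ and $t_h$ be the weights of the arms at $h$ with labels in $S$ and outside $S$, and put $\Sigma=\sum_h\min(s_h,t_h)$. The cut has weight $\sum_h2s_ht_h\ge0.9\,\Sigma$. Suppose for a contradiction that $\Sigma\le1/(600\eps)$.

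For free $h$, set $f(h)=1$ if $s_h\ge t_h$, and $f(h)=0$ otherwise. Thus $\Sigma$ is the total weight of the arms whose label disagrees with the value of $f$ at their vertex. Consider an edge $hv$ between free vertices with $f(h)\ne f(v)$. If it lies in a core, that core disagrees with one of its ends. If it is light at $v$, the label of each stub at $v$ disagrees with $f(h)$ or with $f(v)$. These two cases are paid for by the second kind of arm at $h$ and the third kind at $v$, respectively. So such edges have total weight at most $\Sigma$.

Extend $f$ to the reserved vertices with values in $\{0,1\}$, minimising its energy in $G$, and lift it to $B$ by $f(v^+)=f(v^-)=f(v)$. By minimality, the edges of $G$ at a reserved vertex carry energy at most twice the variance of $f$ on its neighbourhood. Now $\Gamma_{ab}(f)$ is at least the sum of these variances at $a$ and $b$, and $F_0$ gives a thin set by (R2) and Lemma~\ref{lem:thin}. Hence $\cE(f)/2\le\Sigma+\cE(f)/50$, and so $\cE(f)\le1/(200\eps)$.

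By \eqref{eq:smooth}, $g=Pf$ changes by at most $0.1$ along each edge, and $\|f-g\|^2=O(1/\eps)$. If $g(v)\in[0.4,0.6]$ for some $v$, then $|f-g|\ge0.3$ at all $d$ neighbours of $v$, which is impossible. As $G$ is connected, we may assume by symmetry that $g<0.4$ everywhere. Then $f=1$ at only $O(1/\eps)$ vertices. A core in $S$ has at least $\eta d/10$ free vertices, and each of them with $f=0$ contributes at least $\eta/10$ to $\Sigma$. This is a contradiction.

\step{Step 2: turning pairs of arms into connectors.}
All cuts of $\xi\nu_0$ are at least $2K$. By (F1), there is a weighting $z\le\xi\nu_0$ equal to $K$ times a convex combination of spanning trees. Root these trees, and split the weight of each pair according to which of its arms is the \emph{child} and which the \emph{parent}. Each core is then the label of child arms of total $z$-weight at most $K$. Also, the pairs containing any given arm have $z$-weight at most $3\xi$ times the weight of that arm.

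Replace each open arm $(h,X)$ by a uniformly random edge $hu$ of $X$ with $u$ free. Each choice has probability at most $10/(\eta d)$. For a child arm, continue with an $X$-stub at $u$. If the parent arm is closed, we now have a walk between two ports, which we keep with its weight.

If the parent arm is open, we have a walk from a port to $u$, which we call an \emph{arrival} at $(u,X)$. The arrivals at $(u,X)$ have total weight $\Lambda\le3\xi\le1$. This may be too much for the ports adjacent to $u$, so we use arrivals in two ways. Put $\zeta=L^{-95}$.
\begin{enumerate}[label=(\alph*),nosep]
\item Continue each arrival with an $X$-stub at $u$, and multiply its weight by $\min(1,\zeta/\Lambda)$.
\item Join each ordered pair of arrivals at $(u,X)$, with weight equal to the product of their weights divided by $2\Lambda$.
\end{enumerate}
All resulting walks have at most six edges. Discard those whose two ports have the same owner, and shorten the others to paths. This defines $\nu$.

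An edge of $G$ is used, other than as a stub or $X$-stub, with weight $O(\xi/d)$. Stubs at a given vertex are used with total weight $O(\xi\eta)$. The $X$-stubs at $u$ are used with total weight $O(\zeta+K/(\eta d))=O(\zeta)$. By (R3), these uses add $O(\xi\eta/\rho_0+\zeta/(\rho_0\eta^2))/d=O(\xi/d)$ to any edge.

Finally, fix a cut of the cores, and let $Z\ge K$ be its $z$-weight. At $(u,X)$, let $c$ be the weight of the arrivals whose child label is separated from $X$ by the cut. The walks in (a) and (b) contribute $c\min(1,\zeta/\Lambda)$ and $c(\Lambda-c)/\Lambda$ to the cut. One of these is at least $c/2$ unless $c>\Lambda/2>\zeta/2$. If this exception never occurs, the cut has $\nu$-weight at least $Z/2$. If it does occur, then $\zeta/2<c\le10Z/(\eta d)$. In that case the kept walks and those in (a) already give weight at least $\zeta Z\ge\zeta^2\eta d/20\ge K$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:con}]
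By (F1), $4\nu/K$ dominates a convex combination of spanning trees. Apply (F2) to it, and consider only the connectors $p$ in its support. Let $\mathcal L$ be the Laplacian of the conductances, acting on the vectors of sum zero, and let $\chi_p$ be a signed incidence vector of $p$. The vectors $v_p=\sqrt{c_p}\,\mathcal L^{-1/2}\chi_p$ satisfy $\sum v_pv_p^{\mathsf T}=I$ and $\|v_p\|^2\le8\nu_p/K$. Put
\[
Z_p=A_{E(p)}\ \oplus\ K^{-1}\diag(\one_{V(p)})\ \oplus\ \nu_p^{-1}v_pv_p^{\mathsf T}.
\]
By \eqref{eq:A} and the choice of $\eps$, we have $\tr Z_p\le16/K$. By Lemma~\ref{lem:frac} and \eqref{eq:A}, the first two blocks of $\sum\nu_pZ_p$ have norms $O(\xi)$ and $O(\xi/K)$. The third block is $I$. Theorem~\ref{thm:bow} therefore gives a set $\mathcal J$ of connectors such that
\[
\Big\|\sum_{p\in\mathcal J}A_{E(p)}\Big\|\le O(\xi)+\frac{16}{\sqrt K}\le10^{-4},\qquad\qquad \sum_{p\in\mathcal J}\nu_p^{-1}v_pv_p^{\mathsf T}\succeq\frac12I,
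\]
and every vertex lies on at most $17\sqrt K$ members of $\mathcal J$.

Partition the cores into $s$ parts. The vectors $v_p$ of the non-crossing connectors are orthogonal to a subspace of dimension $s-1$. Taking traces on this subspace shows that at least $K(s-1)/16$ members of $\mathcal J$ cross the partition. So $\mathcal J$ contains $\lfloor K/16\rfloor$ disjoint spanning trees, by (F1).

Let $k=10^5$, and consider the matroid on $\mathcal J$ whose bases are the unions of $k$ disjoint spanning trees. Each member of $\mathcal J$ meets at most $120\sqrt K$ others. As $K$ is large, (F3) gives a base consisting of vertex-disjoint connectors. Apply (F4) to the average of its $k$ trees. A given vertex of $G$ has at most $d/k$ neighbours on the resulting random tree in expectation, and each connector contributes at most seven. So whp every vertex has at most $2d/k$ such neighbours.
\end{proof}

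\section{Covering the rest with long cycles}\label{sec:long}

The reservoir can absorb only a sparse set of core edges, so we must avoid creating too many cycles. We read an edge $u^+v^-$ of $B$ as an arc $u\to v$.

\begin{lemma}\label{lem:long}
Let $R$ and $y$ be as in Lemma~\ref{lem:remove}. Then $B-R$ has a perfect matching $M$ such that every directed cycle formed by arcs of $M$ contains at least $T/2$ core edges of $G$.
\end{lemma}

\begin{proof}
Deleting $R$ may have damaged the cores. So apply Lemma~\ref{lem:cores} again, to the $y$-weighted edges of $B-R$ that come from core edges of $G$. Call an arc of $B-R$ \emph{strong} if it lies in one of the new cores, and \emph{weak} otherwise. Any $S\subseteq V$ spans weak arcs of weight at most $5\eta|S|$. We can therefore renumber $V$ so that the weak arcs between any vertex and the later vertices have weight at most $10\eta$.

We will change the weights twice, using the following estimate. Let $w$ be doubly stochastic, with Laplacian $\mathcal L$. For an edge $e=ab$ with $a\in V^+$, put $\chi_e=\one_a-\one_b$, and let $c_{ee'}=\langle\chi_e,\mathcal L^+\chi_{e'}\rangle$. Then $\sum_{e'}w_{e'}c_{ee'}^2$ is the resistance of $e$. For another weighting $w'$ of the same edges, put $x=\sum(w'_e-w_e)\chi_e$. Since $x=\mathcal L\mathcal L^+x$,
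\begin{equation}\label{eq:elec}
|D_{w'}(U)|=|\langle x,\one_U\rangle|\le w(\partial U)\,\max_e\Big|\sum_{e'}(w'_{e'}-w_{e'})c_{ee'}\Big| .
\end{equation}

\step{Step 1: excluding cycles of weak arcs.}
Each vertex $v$ tosses a fair coin. On heads it doubles its weak arcs to later vertices and deletes its weak arcs from later vertices. On tails it does the reverse. Call the result $y_1$. No directed cycle of weak arcs survives, as one sees by considering its earliest vertex.

Resistances are at most $3$, so the energy of the arcs controlled by one coin is $O(\eta)\cE_y$. By Lemma~\ref{lem:conc}, whp $\cE_{y_1}=(1\pm o(1))\cE_y$. By Cauchy--Schwarz, the contributions of the coins to a sum in \eqref{eq:elec} have squares adding up to $O(\eta)$. By Hoeffding's inequality, whp each such sum is $O(L\sqrt\eta)$.

Lemma~\ref{lem:flow} now gives a doubly stochastic $y_2=(1\pm L^{-10})y_1$. Its weights are at most $3/d$ and its resistances are at most $4$. The new cores have degrees at least $\eta/9$ and spectral gap at least $\gamma/2$ under $y_2$.

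\step{Step 2: making cycles wind.}
Give each $v\in V$ an independent uniform label $\varphi(v)\in\mathbb Z_T$. Keep a strong arc $u\to v$ if $\varphi(v)-\varphi(u)\in\{1,2\}$, multiplying its weight by $T/2$. Keep a weak arc if its ends have equal labels, multiplying its weight by $T$. Call the result $y_3$. Every directed cycle in $y_3$ contains a strong arc, and hence at least $T/2$ of them. So it suffices to verify the hypothesis of Lemma~\ref{lem:flow} for $y_3$. This follows from two claims, which we show hold whp:
\begin{equation}\label{eq:two}
\cE_{y_2}\le O(T^2/\gamma)\,\cE_{y_3},\qquad\qquad |D_{y_3}(U)|\le O(TL^3/\sqrt d)\,y_2(\partial U)\quad\text{for all }U .
\end{equation}
Indeed, $T^3L^3/(\gamma\sqrt d)=o(1)$.

Divide the arcs into $O(L)$ classes, according to the first binary digit in which the numbers of their ends differ. For a given class, first reveal the labels of the vertices having $1$ in that digit. These include the later ends of all arcs in the class. After this, the arcs at different earlier ends behave independently, and $y_3$ has conditional mean $y_2$ on the class.

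Fix $e$ in \eqref{eq:elec}, with $w=y_2$. Let $Z_v(j)$ be the contribution to the sum from the arcs in our class with earlier end $v$, if $v$ receives label $j$. By Hoeffding's inequality for the revealed labels, whp
\[
Z_v(j)^2=O(T^2L^2/d)\sum_{e'}y_2(e')c_{ee'}^2
\]
for all $v$ and $j$, where the sum is over those arcs. Thus $\sum_v\max_jZ_v(j)^2=O(T^2L^2/d)$. Hoeffding's inequality for the remaining labels now gives $|\sum_vZ_v(\varphi(v))|=O(TL^2/\sqrt d)$ whp. Summing over the classes proves the second claim.

For the first claim, consider the weak arcs of a class. Whp the revealed labels are such that, whichever label an earlier end receives, its kept weak arcs have weight $O(\eta)$. Apply Lemma~\ref{lem:conc} and sum over the classes. Whp, the energies of the weak arcs under $y_2$ and $y_3$ differ by at most $O(L^2\sqrt\eta)\cE_{y_2}=o(1)\cE_{y_2}$.

Now let $X$ be a new core, with $y_2$-weights $w$, degrees $\delta_a$ and total weight $\vol X$. Let $I_i$ and $J_i$ be the sets of its vertices in $V^+$ and $V^-$ with label $i$. The matrix
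\[
N=\Big(\frac{w_{ab}}{\sqrt{\delta_a\delta_b}}-\frac{\sqrt{\delta_a\delta_b}}{\vol X}\Big)
\]
has norm at most $1-\gamma/2$, and its rows and columns have squared norm at most $L^{-400}$. For $i\ne j$, reveal first which vertices have label $i$ and then which have label $j$. Applying \eqref{eq:sample} twice gives $\|N[I_i,J_j]\|\le(1-\gamma/3)/T$ whp. By Chernoff's bound, the degrees in $X[I_i,J_j]$ are $(1\pm L^{-100})\delta_a/T$, and each $I_i$ and $J_j$ has total degree $(1\pm L^{-100})\vol X/T$ in $X$.

Shift $f$ to have degree-weighted mean zero on $I_i\cup J_j$. As in the proof of Lemma~\ref{lem:flow}, the rank-one term can then only increase its energy. So for $j-i\in\{1,2\}$, the $y_3$-energy of $f$ on $X[I_i,J_j]$ is at least
\[
\frac\gamma8\,\min_c\sum_{a\in I_i\cup J_j}\delta_a(f(a)-c)^2 .
\]
These blocks join consecutive sets in the cyclic sequence $J_1,I_0,J_2,I_1,J_3,\dots$ of length $2T$. Comparing the means of $f$ along this sequence by Cauchy--Schwarz, we find that $\min_c\sum_{a\in X}\delta_a(f(a)-c)^2$ is at most $O(T^2/\gamma)$ times the $y_3$-energy of $f$ on $X$. This minimum is at least half the $y_2$-energy of $f$ on $X$. Summing over the new cores and adding the weak arcs proves the first claim in \eqref{eq:two}.
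\end{proof}

\section{Assembling the Hamilton cycle}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the reservoir of Lemma~\ref{lem:res} and the connectors of Lemma~\ref{lem:con}. Then $F_0\cup F_1$ is a linear forest. Each component is a pair from some $Y_X$, a tail, or two tails joined by a connector. Direct each pair $(a,b)\in Y_X$ from $a$ to $b$, and direct each other component as a path.

By Lemma~\ref{lem:thin}, these arcs form a thin set $H$. Lemmas~\ref{lem:remove} and~\ref{lem:long} give a perfect matching $M$ of the vertices of $B$ not covered by $H$. So $H\cup M$ is a cycle factor on $V$. All its arcs are edges of $G$, except possibly the pairs in the sets $Y_X$.

\step{Marking arcs.}
Mark the last two arcs of each tail. From each cycle consisting only of arcs of $M$, mark one core edge, uniformly and independently at random. Every marked arc is an $X$-pair for exactly one orientation of its core. Let $E_X$ be the set of marked arcs belonging to the oriented core $X$.

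Each arc of $M$ is marked with probability at most $2/T$, and $\sum_b\kappa(a',b)\le8/\eta$. So the random marks contribute at most $16/(T\eta\rho)\le16L^{-9}$ in expectation to each sum defining the load. By Chernoff's bound and (R4), we can fix the marks so that every $E_X$ has load at most $2L^{-8}$.

Say that a cycle \emph{visits} the oriented core $X$ if it contains an arc of $Y_X\cup E_X$. Every cycle visits some oriented core. A cycle containing a tail visits both orientations of its owner, and every core owns a tail by (R3). A cycle containing a connector contains both of its tails, and the connectors form a spanning tree on the cores. Hence the bipartite graph of visits between cycles and oriented cores is connected.

\step{Merging.}
Process the oriented cores one at a time. Let $a_i\to b_i$, for $i\le m$, be the arcs of $Y_X\cup E_X$. Deleting them from the current cycle factor leaves paths, possibly trivial, from each $b_j$ to some $a_{\pi(j)}$, where $\pi$ is a permutation. By (R5), the matrix
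\[
W_{i,\pi(j)}=\kappa(a_i,b_j)/\rho_X
\]
satisfies the hypotheses of Lemma~\ref{lem:mixer}. A Hamilton cycle in its digraph gives edges $a_ib_j$ of $X$ that join all these paths into one cycle.

This step removes the pairs of $Y_X$ and merges all cycles that visit $X$. It changes no other arc and splits no cycle. At the end, all arcs are edges of $G$. Since the graph of visits is connected, they form a single cycle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
In both cases the graph is connected, and every nonzero eigenvalue of $I-P$ is at least $C/d$. Since $\|P\chi\|^2=2/d$, the expression \eqref{eq:res} is at most $2+2/C$. Apply Theorem~\ref{thm:main}, taking $C=2/\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:drg}]
In a distance-regular graph, every power of the adjacency matrix is constant on the diagonal and constant on the edges. As $(I-P)^+$ is a polynomial in $P$, all $nd$ edges of the double cover have the same resistance. With unit weights these resistances sum to less than $2n$, by Foster's theorem. So each is less than $2/d$, and Theorem~\ref{thm:main} applies.
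\end{proof}

\end{document}
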